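# Doubling unstable minimal hypersurfaces in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Σ be a closed two-sided embedded minimal hypersurface whose Jacobi fields, if any, come from Killing fields. We prove that Σ admits embedded minimal doublings converging to 2Σ if and only if it is unstable. Every sufficiently large number of necks then occurs. There is no restriction on the dimension or the Morse index, and no symmetry or further genericity is needed.

## 1. Introduction

Throughout, $\Sigma^d$, $d\ge2$, is a smooth closed connected two-sided embedded minimal hypersurface in a Riemannian manifold $(N^{d+1},g)$. Put
$$V=|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu),\qquad L=\Delta+V,\qquad K=\ker L,\qquad \Lambda=\int_\Sigma V_+ .$$
We call Σ *nondegenerate modulo isometries* if every element of $K$ is the normal component of a Killing field defined near Σ. This includes the case $K=0$.

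A *doubling* of Σ consists of two nearby copies of Σ joined by small catenoidal necks. Butscher and Pacard [BP] doubled the Clifford torus along a lattice and obtained surfaces of small constant mean curvature. They note that keeping the mean curvature zero is much more delicate. The problem of finding a general minimal doubling construction was put forward by Kapouleas [K1]. The best previous results are the following.

* For $d=2$, symmetric doublings were constructed in [KY, K2, KM] and, by eigenvalue optimization, in [KKMS]. Kapouleas and McGrath [KM] also reduced the general problem for $d=2$ to finding suitable families of singular solutions of the Jacobi equation.
* Chu and Stern [CS] proved that, for a generic metric on a closed 3-manifold, every two-sided embedded minimal surface **of index one** has doublings, for some sequence of neck numbers. They raise higher index and higher dimension as further problems.
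* For $d=3$, Kapouleas and Zou [KZ] doubled the equator of $S^4$ and the spherical self-shrinker, using large symmetry groups. They report an announced construction of Kapouleas for equators of all dimensions. By equivariant min-max, Ko [Ko] found minimal hypersurfaces with large first Betti number in spheres of dimension at most 7.

**Theorem A.** *Let Σ be nondegenerate modulo isometries. Then $2\Sigma$ is a varifold limit of closed connected embedded minimal hypersurfaces if and only if Σ is unstable.*

*If Σ is unstable, then for every sufficiently large $n$ there is a smooth closed connected two-sided embedded minimal hypersurface $M_n$ with these properties.*

1. *$M_n$ consists of two graphs over the complement of $n$ small balls in Σ, joined by $n$ necks which converge to catenoids after rescaling.*
2. *$M_n\to2\Sigma$ as varifolds, and $|M_n|<2|\Sigma|$.*
3. *If $V\ge0$, the necks equidistribute with respect to $\Lambda^{-1}V\,dx$, and*
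$$2|\Sigma|-|M_n|=\begin{cases}\exp\big(-(4\pi/\Lambda+o(1))\,n\big),&d=2,\\ (C_d+o(1))\,\Lambda^{d/(d-2)}\,n^{-2/(d-2)},&d\ge3,\end{cases}$$
*where $C_d>0$ depends only on $d$.*

**Corollary B.** *Let $N^{d+1}$ be closed, $3\le d+1\le7$, with a bumpy metric and first min-max width $\omega_1$. Then $N$ contains connected embedded minimal hypersurfaces of area less than $2\omega_1$ and arbitrarily large first Betti number. If $d=2$ and $N$ is orientable, every sufficiently large genus occurs.*

**Corollary C.** *For every $d\ge2$ and every sufficiently large $j$, the manifold $\#_j(S^1\times S^{d-1})$ embeds*

* *in the round $S^{d+1}$ as a minimal hypersurface with finite symmetry group and volume less than $2|S^d|$;*
* *in $\mathbb R^{d+1}$ as a self-shrinker.*

*Moreover, all minimal Clifford products and all Lawson surfaces $\xi_{g,1}$ have minimal doublings with any sufficiently large number of necks.*

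The first item answers, for spheres of every dimension, Yau's request for minimal hypersurfaces without continuous symmetry (Problem 32 of his 1993 list, quoted in [KZ]).

**Idea of the proof.** A neck acts on the gap between the sheets like a small hole with Dirichlet condition. Given the positions of the necks, we choose their sizes $\tau_i$ to minimize $\sum\tau_i^d$ *subject to the holes making Σ stable*. This is a convex problem. Its multiplier is a ground state, which is positive whatever the index of Σ, and this gives embeddedness. We then solve the minimal hypersurface equation up to one horizontal force per neck, and maximize the true area over the positions. A subharmonicity argument shows that the maximum is interior. No nondegeneracy of the maximum is needed.

The use of singular Jacobi fields comes from [BP, K2, KM], and the idea of seeking the doubling of largest area comes from [CS]. Many small holes act as a potential, as in [RT]. Maximizing a reduced energy over separated configurations is familiar from spike problems [LNW]. Our separation argument is modelled on Lieb's argument for Coulomb gases (see [RS]).

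**Conventions.** Until §7, Σ is unstable, so $\Lambda>0$. All statements are for large $n$. Constants, and the symbols $O,o,\lesssim,\asymp$, are uniform in the configuration of necks. They may depend on two numbers $B_1$ and $\theta$ fixed below, unless they are said to depend only on Σ. The $L^2(\Sigma)$ pairing is $\langle\cdot,\cdot\rangle$. We fix a smooth cutoff $\chi$ with values in $[0,1]$, equal to 1 on $[0,\frac12]$ and to 0 on $[1,\infty)$.

## 2. Building blocks

Let $\omega=|S^{d-1}|$. Let $\Phi(r)$ be $\frac1{2\pi}\log r$ if $d=2$, and $-r^{2-d}/((d-2)\omega)$ if $d\ge3$. The catenoid of waist $\tau$ in $\mathbb R^d\times\mathbb R$ is $\{|z|=Z_\tau(|y|)\}$, where
$$Z_\tau(r)=\int_\tau^r\frac{dt}{\sqrt{(t/\tau)^{2d-2}-1}}=q(\tau)\big(a(\tau)+\Phi(r)\big)+O(\tau^{3d-3}r^{4-3d}).\tag{1}$$
The expansion holds for $r\ge2\tau$ and can be differentiated in $r$ and $\tau$. Here $q(\tau)=\omega\tau^{d-1}$. The function $a$ and a constant $\gamma$ are given by
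$$a=\tfrac1{2\pi}\log\tfrac2\tau,\ \ \gamma=\pi\quad(d=2);\qquad a=\tfrac\kappa\omega\tau^{2-d},\ \ \gamma=\tfrac{d-2}d\omega\kappa,\ \ \kappa=Z_1(\infty)\quad(d\ge3).$$
In both cases $(\gamma\tau^d)'=-q^2a'$.

For $x\in\Sigma$ there is a solution of $LG_x=\delta_x$ on a ball of fixed small radius, depending smoothly on $x$, such that in normal coordinates $y$
$$G_x=\Phi(|y|)+R_x(y),\qquad |D^jR_x|\le C_j|y|^{4-d-j}\,\big|\log|y|\big|.\tag{2}$$
For $d\ge4$, take the Dirichlet Green function and use Hadamard's expansion [H, §17.4]. For $d=2,3$ that expansion has an additional affine term. Remove it by subtracting the solution of $Lu=0$ with suitable affine boundary values.

Set
$$\ell=n^{-1/d},\qquad \delta=\theta\ell,\qquad \rho=10^{-d-2}\delta,$$
and define
$$\Gamma_x=\chi(|y|/\rho)\,(G_x-\Phi(\rho)),\qquad \beta_x=\delta_x-L\Gamma_x,\qquad b(x)=\Phi(\rho)-\langle\Gamma_x,\beta_x\rangle .$$
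The function $\beta_x$ is smooth and supported in $B_\rho(x)$. By (2), $\rho^d\beta_x(\rho\,\cdot)$ differs by $O(\rho)$ in $C^1$ from a fixed radial function of integral one. Also $b=\Phi(\rho)+O(\rho^{2-d})=o(n)$, and
$$u(x)=\langle u,\beta_x\rangle+\langle Lu,\Gamma_x\rangle\qquad(u\in C^2).\tag{3}$$

Let $\mathcal C_t$ be the set of $p=(p_1,\dots,p_n)\in\Sigma^n$ with all mutual distances at least $t$. For $p\in\mathcal C_{4\rho}$ write $\beta_i=\beta_{p_i}$, $\Gamma_i=\Gamma_{p_i}$, $r_i=\operatorname{dist}(p_i,\cdot)$ and $\bar u_i=\langle u,\beta_i\rangle$.

## 3. Choosing the neck sizes

For $p\in\mathcal C_{4\rho}$ and weights $w_i\geq0$, put
$$P_wu=-Lu+\sum_iw_i\bar u_i\beta_i .$$
Let $\lambda(p,w)$ be the lowest eigenvalue of this self-adjoint operator.

**Lemma 1.** *Let $w\in[0,B_1/n]^n$. Then $\lambda$ is simple, with a uniform spectral gap. Its eigenfunction can be normalized so that $c\le\varphi\le\max\varphi=1$, and then $\|\varphi\|_{C^{1,3/4}}\le C$. If $\lambda=0$, the following also hold.*

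*(a) $\sum w_i\varphi(p_i)\ge c_0$, where $c_0>0$ depends only on Σ.*

*(b) $\inf_t\|u-t\varphi\|_\infty\le C\|P_wu\|_{L^{2d/3}}$.*

*(c) Suppose $0<\sigma\le1$, $w_i\le\tilde w_i\le C/n$ for all $i$, and $\tilde w_i\ge(1+\sigma)w_i$ for $i\ge2$. Then $\|u\|_\infty\le C\sigma^{-1}\|P_{\tilde w}u\|_{L^{2d/3}}$.*

*Proof.* The $\beta_i$ have disjoint supports, so $u\mapsto\sum w_i\bar u_i\beta_i$ is uniformly bounded on every $L^t$. Hence normalized eigenfunctions with bounded eigenvalue are bounded in every $W^{2,t}$, $t<\infty$.

Along any sequence with $n\to\infty$, a subsequence of $\sum w_i\delta_{p_i}$ converges to $\varrho\,dx$ with $0\le\varrho\in L^\infty$. By this compactness and the min-max principle, the first two eigenvalues of $P_w$ converge to those of $-L+\varrho$, and the eigenfunctions subconverge in $C^1$. The limit has a simple, strictly positive ground state. This proves the first assertions.

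If $\lambda=0$, the limit satisfies $L\varphi=\varrho\varphi\ge0$. The mean value inequality gives $1=\max\varphi\le C_\Sigma\int\varphi$. Let $\varphi_0>0$ satisfy $L\varphi_0=\mu_0\varphi_0$; instability means $\mu_0>0$. Then $\int\varrho\varphi\varphi_0=\mu_0\int\varphi\varphi_0$, which proves (a).

Write $u=t\varphi+u^\perp$. Then $\langle P_wu,u\rangle\ge c\|u^\perp\|_{L^2}^2$, and (a) gives $\sum_{i\ge2}w_i\bar u_i^2\ge ct^2-C\|u^\perp\|_{L^2}^2$. Thus $P_{\tilde w}\ge c\sigma$. Since $2d/3>d/2$, both operators $P=P_w,P_{\tilde w}$ satisfy
$$\|u\|_\infty\le C\big(\|Pu\|_{L^{2d/3}}+\|u\|_{L^2}\big).$$
Combining these facts with $\langle Pu,u\rangle\le C\|Pu\|_{L^{2d/3}}\|u\|_\infty$ gives (b) and (c). ∎

To a weight $w_i\in(0,B_1/n]$ we associate a size $\tau_i$ by
$$\frac1{w_i}=a(\tau_i)+b(p_i),$$
and we put $\tau_i=0$ if $w_i=0$. Let $F_i(\tau)=q(\tau)(a(\tau)+b(p_i))$ and $q_i=q(\tau_i)$. Since $b=o(n)$, we have at $\tau_i$
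$$q_i=w_iF_i,\qquad w_i=\frac{1+o(1)}{a},\qquad\frac{d\log F_i}{d\log\tau_i}=1+o(1),\qquad \frac{d(\gamma\tau_i^d)}{dw_i}=F_i^2,\tag{4}$$
$$\frac{d\log w_i}{d\log\tau_i}=\frac{w_i}{2\pi}\ \ (d=2),\qquad \frac{d\log w_i}{d\log\tau_i}=d-2+o(1)\ \ (d\ge3).\tag{5}$$
In particular, $\tau_i^d$ is a strictly convex $C^1$ function of $w_i\in[0,B_1/n]$. The eigenvalue $\lambda$ is concave in $w$. So the following is a convex problem:
$$\mathcal E(p)=\min\Big\{\gamma\sum_i\tau_i^d:\ w\in[0,B_1/n]^n,\ \lambda(p,w)\ge0\Big\}.$$
We set $\mathcal E=\infty$ if no $w$ is admissible. The function $\mathcal E$ is lower semicontinuous.

Put $E_n(B)=\gamma n\,(a^{-1}(n/B))^d$. This equals $4\pi ne^{-4\pi n/B}$ if $d=2$, and $\gamma n(\kappa B/\omega n)^{d/(d-2)}$ if $d\ge3$. We shall take $B_1>4\Lambda$.

If $\theta$ is small, depending only on Σ, there are configurations $p^n\in\mathcal C_\delta$ whose empirical measures converge to $\Lambda^{-1}V_+dx$. To construct them, divide Σ into small cells and use a grid in each. With all weights equal to $B'/n$, where $B'>\Lambda$, the limit operator $-\Delta-V+(B'/\Lambda)V_+$ is positive definite. Therefore, for each fixed $B>\Lambda$ and large $n$,
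$$\mathcal E(p^n)\le E_n(B).\tag{6}$$
Define
$$\mathcal U=\{p\in\operatorname{int}\mathcal C_{4\rho}:\ \mathcal E(p)<E_n(3\Lambda)\}.$$

**Proposition 2.** *There is $B_1$, depending only on Σ, such that $\mathcal U$ is open and the following holds. For $p\in\mathcal U$ the minimizer is unique, and there is a function $v>0$ with*
$$Lv=\sum_iq_i\beta_i,\qquad\bar v_i=F_i(\tau_i).\tag{7}$$
*Both $\tau$ and $v$ depend smoothly on $p$. With $\varepsilon=\max\tau_i$ and $Q=\varepsilon^{d-1}$,*
$$\tau_i\asymp\varepsilon,\qquad w_i\asymp 1/n,\qquad v\asymp nQ,\qquad\|v\|_{C^{1,3/4}}\lesssim nQ .$$
*In particular, $n\asymp|\log\varepsilon|$ if $d=2$, and $n\asymp\varepsilon^{2-d}$ if $d\ge3$.*

*Proof.* Uniqueness follows from strict convexity. We have $\partial\lambda/\partial w_i=\bar\varphi_i^2/\|\varphi\|_{L^2}^2>0$. The corner $w_i\equiv B_1/n$ costs more than $E_n(3\Lambda)$. So it is not the minimizer, and it has $\lambda>0$.

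The Kuhn–Tucker conditions therefore apply. They give a nonnegative multiple $v$ of $\varphi$ such that $F_i\le\bar v_i$ when $w_i>0$, and $F_i\ge\bar v_i$ when $w_i<B_1/n$. Some $w_i$ is positive because Σ is unstable. Hence $v>0$, $\lambda=0$, and all $w_i$ are positive.

We next show that the upper constraint is inactive. If $d=2$, the cost bound gives $nw_i\le4\Lambda$ directly. If $d\ge3$, it gives
$$\frac1n\sum(nw_i)^{d/(d-2)}\le(4\Lambda)^{d/(d-2)}.$$
So $\sum w_i\le4\Lambda$, and $\sum_{nw_i>B}w_i\le c_0/2$ for some $B$ depending only on Σ. By Lemma 1(a), some index $i$ has $nw_i\le B$ and $\varphi(p_i)\ge c_0/(8\Lambda)$. If $B_1>B$, then for every $j$
$$F_j\le\bar v_j\le C_\Sigma\bar v_i=C_\Sigma F_i .$$
Thus $nw_j\le C'_\Sigma B$. Choose $B_1$ larger than this. Then $\bar v_i=F_i$ for all $i$, and $P_wv=0$ is (7).

Lemma 1 gives $F_i\asymp F_j$, hence $\tau_i\asymp\tau_j$ and $w_i\asymp w_j$. Together with $\sum w_i\ge c_0$, this gives the stated estimates.

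Finally, regard (7) as an equation for $v$ by substituting $\tau_i=F_i^{-1}(\bar v_i)$. Its linearization is $-P_{w^*}$, where $w_i^*=q'(\tau_i)/F_i'(\tau_i)$. By (4) and (5), $c/n\le w_i^*/w_i-1\le C$ if $d=2$, and $w_i^*/w_i-1\asymp1$ if $d\ge3$. Lemma 1(c) gives
$$\|u\|_\infty\le C|\log\varepsilon|\,\|P_{w^*}u\|_\infty.\tag{8}$$
The implicit function theorem continues the solution smoothly to nearby $p$. The continued $v$ is positive, hence a ground state. It therefore satisfies the Kuhn–Tucker conditions and gives the minimizer. ∎

We also need to know how $v$ changes when one point moves. Let $S_x=(\Delta-1)^{-1}\beta_x$. The singularity of the Green kernel and the almost radial symmetry of $\beta_x$ give
$$\|S_x\|_{C^1}\lesssim\ell^{1-d}=\ell n,\qquad\nabla S_x(x)=o(\ell n).\tag{9}$$

**Lemma 3.** *Let $p=(x,p_2,\dots,p_n)$ and $p'=(x',p_2,\dots,p_n)$ lie in $\mathcal U$, and let primes denote quantities belonging to $p'$. If $d=2$, assume $\operatorname{dist}(x,x')=O(\ell)$. Put $U=v-q_1S_x$. Then $\varepsilon'\asymp\varepsilon$ and*
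$$v'=v+O(\ell nQ),\qquad\nabla v'(x')=(1+O(\ell))\nabla U(x')+o(\ell nQ).$$
*If $\operatorname{dist}(x,x')=O(\ell)$, then also $q_1'=(1+O(\ell))q_1$.*

*Proof.* We claim that for some $t=1+O(\ell)$,
$$v'-tv=O(\ell^{3/2}nQ),\qquad q_j'-tq_j=O(\ell^{3/2}Q)\quad(j\ge2).\tag{10}$$
Note that $\|\beta_x\|_{L^{2d/3}}\lesssim\ell^{3/2}n$.

Suppose $d\ge3$. Then $\varepsilon'\asymp\varepsilon$ by Proposition 2. For $j\ge2$, (4) and (5) let us write $q_j'-q_j=\tilde w_j(\bar v_j'-\bar v_j)$ with $(1+c)w_j\le\tilde w_j\le C/n$. Put $\tilde w_1=w_1$. Then $P_{\tilde w}(v'-v)$ is a combination of $\beta_x$ and $\beta_{x'}$ with coefficients $O(Q)$. Lemma 1(c) gives (10) with $t=1$.

Suppose $d=2$. Insert (7) into $\langle Lv',v\rangle=\langle Lv,v'\rangle$. Using the $C^1$ bounds for the terms with $j=1$, we get
$$\sum_{j\ge1}q_jq_j'\log(\tau_j'/\tau_j)=O(\ell nQQ').\tag{11}$$
Each logarithm is $\log(\varepsilon'/\varepsilon)+O(1)$, so $\varepsilon'\asymp\varepsilon$. Hence $w_j'-w_j=O(n^{-2})$ for $j\geq 2$, and $\|P_wv'\|_{L^{2d/3}}\lesssim\ell^{3/2}nQ$. Lemma 1(b) gives (10) for some $t\asymp1$. Substituting in (11) gives $\log t=O(\ell)$.

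In both cases, put $U'=v'-q_1'S_{x'}$. Then
$$(\Delta-1)(U'-tU)=\sum_{j\ge2}(q_j'-tq_j)\beta_j-(V+1)(v'-tv)=O(\ell^{3/2}nQ).$$
So $\|U'-tU\|_{C^1}\lesssim\ell^{3/2}nQ$, and (9) gives the gradient formula. The last assertion follows from $\bar v_1'=(1+O(\ell))\bar v_1$, from $b(x')-b(x)=O(\ell^2n)$, and from (4). ∎

## 4. Choosing the neck positions

The next proposition is proved in §§5–6.

**Proposition 4.** *For each $p\in\mathcal U$ there is a smooth embedded doubling $M_p$, with necks at the $p_i$, of the form described in Theorem A(1). As $n\to\infty$, $M_p\to2\Sigma$. The area $\mathcal A(p)=|M_p|$ is $C^1$ on $\mathcal U$, and:*

*(a) $2|\Sigma|-\mathcal A(p)=(1+o(1))\,\mathcal E(p)$;*

*(b) $\nabla_{p_i}\mathcal A=2q_i\nabla v(p_i)+o(\ell nQ^2)$;*

*(c) if $p$ is a critical point of $\mathcal A$, then $M_p$ is minimal.*

Fix $\theta$ so small that (6) holds and
$$\tfrac12c_0\,\theta^{-d}\big(\Phi(2)-\Phi(1)\big)>3\|V\|_\infty+1.\tag{12}$$
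This is possible because $c_0$ does not depend on $\theta$. The set
$$\mathcal W=\{p\in\mathcal C_{5\rho}:\ \mathcal E(p)\le0.9\,E_n(3\Lambda)\}$$
is a compact subset of $\mathcal U$, and it contains $p^n$.

**Proposition 5.** *Every maximizer $p^*$ of $\mathcal A$ on $\mathcal W\cap\mathcal C_\delta$ is an interior point of that set.*

*Proof.* We have $E_n(2\Lambda)\le\frac23E_n(3\Lambda)$. By (6) and Proposition 4(a), for $p\in\mathcal U$,
$$\mathcal A(p)\ge\mathcal A(p^*)\quad\Longrightarrow\quad\mathcal E(p)\le0.7\,E_n(3\Lambda).\tag{13}$$
So it suffices to exclude $\operatorname{dist}(p_1^*,p_2^*)=\delta$. Suppose this equality holds.

Freeze $p_j=p_j^*$ for $j\ge2$. Put
$$\Sigma'=\Sigma\setminus\bigcup_{j\ge2}B_{5\rho}(p_j),\qquad A(x)=\mathcal A(x,p_2,\dots,p_n).$$
Let $x$ maximize $A$ among the points of $\Sigma'$ whose configuration lies in $\mathcal W$. We shall show that every such $x$ has $\operatorname{dist}(x,p_j)>\delta$ for all $j\ge2$. Its configuration then lies in $\mathcal C_\delta$, so $A(x)\le A(p_1^*)$. Thus $p_1^*$ is itself such a maximizer, which is a contradiction.

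From now on $v,w,q_j,Q,U$ refer to $(x,p_2,\dots,p_n)$.

*Step 0: admissible moves.* Any $x'\in\Sigma'$ is joined to $x$ by a path in $\Sigma'$ of length $O(\operatorname{dist}(x,x'))$. If $d=2$, consider only $\operatorname{dist}(x,x')\le3\delta$. While the configuration remains in $\mathcal W$, Lemma 3 and Proposition 4(b) give
$$|\nabla A|\lesssim nQ^2\asymp\varepsilon^{d-2}\mathcal E .$$
So $A$ changes by $o(\mathcal E)$ along the path. By (13) and Proposition 4(a), the configuration never leaves $\mathcal W$. Hence $A(x')\le A(x)$, and we may integrate Proposition 4(b) along the path.

*Step 1: $nw_1\ge c_0/2$.* By Lemma 1(a), it is enough to show that $w_1=(1+o(1))\max_jw_j$. For $d=2$ this follows from $\tau_i\asymp\tau_j$.

For $d\ge3$, Lemma 3 gives $q_1'=(1+o(1))\,\omega\,(v(x')/\kappa)^{d-1}$ and $\nabla v'(x')=\nabla v(x')+o(nQ)$. Integrating, we obtain
$$0\ge A(x')-A(x)=\frac{2\omega}{d\kappa^{d-1}}\big(v(x')^d-v(x)^d\big)+o(\varepsilon^d).$$
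Since $\Sigma'$ is $5\rho$-dense, $v(x)=(1+o(1))\max v$. The assertion follows from (4) and (7).

*Step 2: an upper bound on a sphere.* At most $10^d$ of the points $p_j$ lie within $4\delta$ of $x$. Each ball $B_{5\rho}(p_j)$ meets the spheres about $x$ for an interval of radii of length at most $10\rho$. By the choice of $\rho$, some sphere $S=\partial B_t(x)$ with $2\delta\le t\le3\delta$ lies in $\Sigma'$.

By Proposition 2 and (9), $|\nabla U|\lesssim nQ$, and $\nabla U$ oscillates by $O(\ell^{3/4}nQ)$ on balls of radius $O(\ell)$. Lemma 3 and Proposition 4(b) therefore give, for $x'\in S$,
$$0\ge A(x')-A(x)=2q_1\big(U(x')-U(x)\big)+O\big(\ell^2Q|\nabla U(x)|\big)+o(\ell^2nQ^2).$$
Taking $x'$ in the direction of $\nabla U(x)$ shows that $|\nabla U(x)|=o(nQ)$. Consequently
$$U\le U(x)+o(\ell^2nQ)\quad\text{on }S.\tag{14}$$

*Step 3: subharmonicity.* Suppose $\operatorname{dist}(x,p_j)\le\delta$ for some $j\ge2$. In geodesic polar coordinates, the angular average of $U$ on $S$ satisfies
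$$\operatorname{avg}_SU-U(x)=\int_{B_t(x)}\big(\Phi(t)-\Phi(\operatorname{dist}(x,\cdot))\big)\Delta U+O(t^3\|\nabla U\|_\infty).$$
Here $\Delta U=\sum_{i\ge2}q_i\beta_i-Vv+o(nQ)$.

The support of each $\beta_i$, $i\geq2$, misses $S$ and is at distance at least $4\rho$ from $x$. By (3), each $p_i\in B_t(x)$ contributes
$$q_i\big(\Phi(t)-\Phi(\operatorname{dist}(x,p_i))\big)+o(\ell^2nQ),$$
and the main term is nonnegative. For $i=j$ we have $q_j=(1+o(1))q_1=(1+o(1))w_1v(x)$. The kernel has integral $(1+o(1))t^2/2d\le3\delta^2$. Therefore
$$\operatorname{avg}_SU-U(x)\ge\delta^2v(x)\Big(w_1\delta^{-d}\big(\Phi(2)-\Phi(1)\big)-3\|V\|_\infty-o(1)\Big).$$
By Step 1 and (12), the right side is at least $c\,\ell^2nQ$. This contradicts (14). ∎

## 5. Construction of $M_p$

### 5.1 Norms

Fix $p\in\mathcal U$. We write $X\lessapprox Y$, or $X=O^*(Y)$, for $|X|\le C|\log\varepsilon|^CY$. By Proposition 2, $\varepsilon\lesssim nQ\lessapprox\varepsilon$. Put
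$$s=\varepsilon^{1-1/d},\qquad r=\min\{\rho,\max\{\varepsilon,\min_ir_i\}\},\qquad m=Qr^{-d}.$$
Then $s^d=Q$, $s^2\le\varepsilon$, $\varepsilon/s=\varepsilon^{1/d}$ and $s/\ell\lessapprox\varepsilon^{1/d}$. We have $m\ge1$ exactly where $r\le s$. We shall use repeatedly that
$$\varepsilon\lesssim m,\qquad r^2m\le\varepsilon,\qquad(\varepsilon+rm)^2\lesssim\varepsilon m,\qquad\int_{B_\rho(x)}m\lessapprox Q,\qquad\int_\Sigma m\lessapprox\varepsilon.\tag{15}$$
Let $|f|_*(x)$ be the scale-invariant $C^{0,1/2}$ norm of $f$ on the ball of radius $cr(x)$ about $x$. Define
$$\|f\|_0=\sup\frac{|f|_*}m,\qquad\|u\|_2=\sup\Big(\frac{|u|}\varepsilon+\frac{|\nabla u|}{\varepsilon+rm}+\frac{|\nabla^2u|_*}m\Big).$$

**Lemma 6.** *Let $Lu=f$ on Σ, with $u\perp K$. Then $\|u\|_2\lessapprox\|f\|_0$. Also $|u|+|\nabla u|+|\nabla^2u|_*\lessapprox\sup|f|_*$.*

*Proof.* The $j$-th derivatives of the Green kernel of $L$ on $K^\perp$ are $O(\operatorname{dist}^{2-d-j})$, with a logarithm if $d=2$ and $j=0$. Let $\|f\|_0=1$, and split $f$ smoothly into three parts according to the distance from $x$.

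The part within distance $cr(x)$ contributes $O^*(r^{2-j}m)$ to $\nabla^ju(x)$, $j\le2$, by the scaled Schauder estimate. This includes the Hölder bound. The remaining part within distance $\rho$ has mass $O^*(Q)$, so it contributes $O^*(Qr^{2-d-j})$ for $j\le3$. For the last part, cover Σ by balls of radius $\rho$, each carrying mass $O^*(Q)$. Summing gives $O^*(nQ)$ for $j\le2$ and $O^*(nQ/\rho)$ for $j=3$.

This proves the first estimate. The same splitting with a constant in place of $m$ proves the second. ∎

### 5.2 The initial hypersurface

Use Fermi coordinates $(x,z)$ near Σ, and near $p_i$ write $x=\exp_{p_i}y$. Derivatives in $y$ are denoted by $D$. Put
$$h=v+\sum_iq_i\Gamma_i,\qquad h_i=q_i\big(a(\tau_i)+\Phi(r_i)\big),\qquad Z_i=Z_{\tau_i}(r_i).$$
Then $Lh=0$ away from the $p_i$. By (3) and (7), $v(p_i)=q_i(a(\tau_i)+\Phi(\rho))$. Hence $h-h_i=v-v(p_i)+q_iR_{p_i}$ for $r_i\le\rho/2$. From (1), (2) and Lemma 6,
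$$h-h_i=\nabla v(p_i)\cdot y+O^*(\varepsilon r^2),\qquad Z_i-h_i=O\big(r(rm)^3\big).\tag{16}$$
These hold for $2\tau_i\le r_i\le\rho/2$ and $2\tau_i\le r_i\le\rho$ respectively, with the corresponding scaled $C^{2,1/2}$ bounds.

Let $\eta=1-\sum\chi(r_i/8\tau_i)$. Define $u^0$ by the two compatible formulas
$$u^0=Z_i+\eta\,(h-h_i)\quad(\tau_i\le r_i\le\rho/2),\qquad u^0=h+\sum_i\chi(r_i/\rho)(Z_i-h_i)\quad(\text{all }r_i\ge8\tau_i).$$
For $r_i\le s$ we have $u^0-Z_i=o(\varepsilon)$. For $s\le r_i\le\rho/2$ we have $Z_i\gtrsim nQ$ and $h-h_i=o(nQ)$. Elsewhere $u^0=(1+o(1))v$. Thus
$$\varepsilon\lesssim u^0\lessapprox\varepsilon\qquad\text{where all }r_i\ge2\tau_i.\tag{17}$$
It follows that $M^0=\{|z|=u^0\}$ is a smooth embedded hypersurface. It bounds $\Omega^0=\{|z|<u^0\}$, whose closure misses the axes $r_i=0$.

Call the parts $r_i\le8\tau_i$ the *cores*, and the two graphs over $\{\text{all }r_i\ge2\tau_i\}$ the *sheets*. We use the norms above on $M^0$, with the metric of Σ on the sheets and that of the catenoid on the cores. On the sheets, $\|u^0\|_2\lessapprox1$ and $|\nabla u^0|\le C$.

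Let $\nu$ denote the outward normal, and let $H=\operatorname{div}\nu$. On the unit catenoid fix a rotationally invariant vector field $X$ with $X\cdot\nu>0$ and $X=\pm\partial_z$ for $|y|\ge2$. Transfer it to $M^0$ by rescaling the base points. Let $M_\phi=\partial\Omega_\phi$ be obtained by adding $\phi X$ in coordinates. Its sheets are $z=\pm(u^0+\phi^\pm)$. By (17), it is embedded if $\|\phi\|_2\le\varepsilon^{1/2}$.

Let $\mathcal L$ be the linearization of $\phi\mapsto-H(M_\phi)$ at $0$. Identify $M^0\cap\{r_i\le s\}$ vertically with part of the Euclidean catenoid of waist $\tau_i$. The corresponding Euclidean operator is $\mathcal L_i\phi=J((X\cdot\nu)\phi)$, where $J$ is the Jacobi operator of the catenoid.

**Lemma 7.** *We have $\|H(M^0)\|_0\lessapprox\varepsilon$. The second derivative of $\phi\mapsto H(M_\phi)$ has norm $O^*(1)$ for $\|\phi\|_2\le\varepsilon^{1/2}$. Moreover,*
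$$|(\mathcal L-L)\phi|_*\lessapprox\big(\varepsilon+(\varepsilon/r)^2\big)m\,\|\phi\|_2\quad\text{on the sheets},\tag{18}$$
$$|(\mathcal L-\mathcal L_i)\phi|_*\lessapprox\varepsilon m\,\|\phi\|_2\quad\text{for }r_i\le s.\tag{19}$$

*Proof.* After rescaling a core by $1/\tau_i$, the metric and the hypersurface are within $O^*(\varepsilon)$ of the Euclidean metric and the unit catenoid. This gives all the assertions on the cores.

For a graph $z=\pm u$,
$$-H=\operatorname{div}\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}+Vu+u\,\mathbf a(x,u,\nabla u)\cdot\nabla^2u+\mathbf b(x,u,\nabla u),$$
where $\mathbf a,\mathbf b$ are smooth and $\mathbf b$ vanishes to second order at $(u,\nabla u)=0$. This formula and (15) give the bound on the second derivative.

At $u^0$, the last two terms and their linearizations on $\|\phi\|_2\le1$ are $O^*(\varepsilon m)$. The difference between the first term and $\Delta u$, and its linearization, are $O^*((\varepsilon+rm)^2m)$. Since $rm\le\varepsilon/r$, this proves (18).

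Where $r\ge s$ we have $(\varepsilon+rm)^2\lesssim\varepsilon$, and $Lu^0=L(u^0-h)=O((rm)^2m)$ by (16). So $H=O^*(\varepsilon m)$ there.

Where $r_i\le s$ we have $m\ge1$. Dropping $Vu$ and replacing the metric of Σ by the Euclidean one costs $O^*(\varepsilon)$. By (16), $u^0-Z_i$ has gradient $O^*(\varepsilon)$ and Hessian $O^*(\varepsilon m)$, so replacing $u^0$ by $Z_i$ costs $O^*(\varepsilon m)$. These statements hold for both the operator and its linearization. Since the catenoid is minimal, the lemma follows. ∎

### 5.3 The constrained equation

For $\xi\in T_{p_i}\Sigma$, put
$$\psi_{i,\xi}=\chi(|y|/\rho)\,|y|^{-d-3}\,\xi\cdot y .$$
This function is smooth near $\overline{\Omega_\phi}$. It does not depend on the neck sizes or on the other points, which will be important in §6. For $\xi=(\xi_i)$ and $k\in K$, put
$$\Psi_i=\tau_i^{d+1}\psi_{i,\xi_i},\qquad\Psi=\sum_i\Psi_i+z\,k(x).$$
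Note that $|\Psi_i|+r|D\Psi_i|\lesssim|\xi_i|\,m\,(\varepsilon/r)^2$. We solve
$$H(M_\phi)=\Psi,\qquad\int_{\Omega_\phi}\psi_{i,\xi'}=0\ \ (\text{all }i,\xi'),\qquad\int_{\Omega_\phi}zk'=0\ \ (\text{all }k'\in K).\tag{20}$$
Write this as $\mathcal G(\phi,\xi,k)=0$, where
$$\mathcal G=\Big(\Psi-H,\ \ \tau_i\int_{\Omega_\phi}\psi_{i,\bullet},\ \ \varepsilon^{-2}\int_{\Omega_\phi}z\,\bullet\Big).$$
The unknown has norm $\|\phi\|_2+\max|\xi_i|+\|k\|$. On the target we use $\|\cdot\|_0$ and the maximum of the finite-dimensional norms.

The functions $\psi_{i,\xi}$ are odd in $y$, while $Z_i$ is even and $u^0-Z_i=O^*(\varepsilon r)$. The functions $zk'$ are odd in $z$, while $\Omega^0$ is symmetric and the volume form is $(1+O(z^2))\,dx\,dz$. These facts, Lemma 7 and scaling give
$$\|\mathcal G(0)\|\lessapprox\varepsilon,\qquad\|D^2\mathcal G\|\lessapprox1\ \text{ on the ball of radius }\varepsilon^{1/2}.\tag{21}$$

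To invert $D\mathcal G(0)$ we use the linear theory of the catenoid. Let $C^{j,1/2}_\mu$ be the usual weighted Hölder space of functions of size $O(|y|^\mu)$.

**Lemma 8.** *On the unit catenoid, let $N_0=\partial_z\cdot\nu$ and $N_1=(y,z)\cdot\nu$. Suppose $f\in C^{0,1/2}_{-d-1/2}$ is orthogonal to $N_0$ and $N_1$, and let $e\in\mathbb R^d$. Then there are $u\in C^{2,1/2}_{3/2-d}$ and $\xi\in\mathbb R^d$, depending linearly and boundedly on $(f,e)$, with*
$$Ju+|y|^{-d-3}\xi\cdot y=f,\qquad\int u\,|y|^{-d-3}y=e .$$

*Proof.* The indicial roots of $J$ at the two ends are integers. By the standard theory [LM] (see [MP, FP] for catenoids), $J:C^{2,1/2}_{3/2-d}\to C^{0,1/2}_{-d-1/2}$ is Fredholm, and its range is the annihilator of the Jacobi fields of growth $O(|y|^{1/2})$.

To find these fields, separate variables. Degree zero gives $N_0$ and $N_1$. Degree one gives the horizontal translations $-|y|^{-d}y_a$; the other solutions are rotations and grow linearly. In higher degrees, such a solution decays faster than the positive degree-one profile $|y|^{1-d}$. The maximum principle for the quotient shows that it vanishes.

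The pairing between the translations and the functions $|y|^{-d-3}y_a$ is a nonzero multiple of the identity. So we can choose $\xi$ to solve the equation, and then add a translation to meet the constraint. ∎

**Proposition 9.** *$D\mathcal G(0)$ is invertible, and its inverse has norm $O^*(1)$.*

*Proof.* The operator is Fredholm of index zero. It suffices to construct a linear approximate right inverse of norm $O^*(1)$ with error $o(1)$. Take data of norm one, with first component $f$. Put $\zeta_i=\chi(r_i/s)$.

*Step 1: the sheets.* Let $k^\pm$ be the projection of $\eta f^\pm$ onto $K$. Solve $Lu^\pm=\eta f^\pm-k^\pm$ with $u^\pm\perp K$. By (15) and Lemma 6, $\|k^\pm\|\lessapprox\varepsilon$ and $\|u^\pm\|_2\lessapprox1$.

Transfer $N_0,N_1$ to the catenoid of waist $\tau_i$ by rescaling the base points. For $j=0,1$, define
$$I_{i,j}=\int\zeta_iN_j\,\big(f-\mathcal L(\eta u)\big)=O^*(Q),$$
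using the area element of the catenoid.

*Step 2: matching heights and fluxes.* We look for $\phi^{\rm out}=\eta(u^\pm+g^\pm)$, where
$$g^\pm=v^\pm+\sum_i\mu_i^\pm\Gamma_i,\qquad Lv^\pm=\sum_i\mu_i^\pm\beta_i+k^\pm\mp\eta u^0k.\tag{22}$$
The unknowns will satisfy
$$|\mu_i^\pm|\lessapprox Q,\qquad\|k\|\lessapprox1,\qquad|v^\pm|+|\nabla v^\pm|+|\nabla^2v^\pm|_*\lessapprox\varepsilon.\tag{23}$$
Assume (23) for the moment, and put $f'=f-zk-\mathcal L\phi^{\rm out}$. Outside the cores, $f'=(L-\mathcal L)\phi^{\rm out}$. So (18) gives
$$|f'|_*\lessapprox\big(\varepsilon+(\varepsilon/r)^2\big)m\quad\text{on }M^0.\tag{24}$$
By (19),
$$\int\zeta_iN_jf'=I_{i,j}-\int\zeta_iN_j\,\mathcal L_i(\eta g)+O^*(\varepsilon Q).\tag{25}$$

We compute the last integral. On the ends, $\mathcal L_i=\operatorname{div}(\mathbf MD\,\cdot)$, where $\mathbf M=I+O(s^2)$ on the support of $D\zeta_i$. Put $\tilde N_j=N_j/(X\cdot\nu)$, so that $\tilde N_0=\pm1$ and $\tilde N_1=\partial_\tau Z_\tau$. Green's formula turns the integral into
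$$\sum_\pm\int D\zeta_i\cdot\mathbf M\big(g^\pm D\tilde N_j-\tilde N_jDg^\pm\big)\,dy .$$
On the support of $D\zeta_i$ we have, with the corresponding gradient bounds,
$$g^\pm=v^\pm(p_i)+\mu_i^\pm(\Phi-\Phi(\rho))+\nabla v^\pm(p_i)\cdot y+O^*(\varepsilon s^2),\qquad \tilde N_1=(qa)'+q'\Phi+O(s^4/\varepsilon).$$
The linear term drops out by parity, and $\int D\zeta_i\cdot D\Phi=-1$.

Let a hat denote the sum of the $+$ and $-$ quantities, and a check their difference. Express $\hat v(p_i)$ by (3). Up to $O^*(\varepsilon Q)$, the integral equals
$$\check\mu_i\quad(j=0),\qquad\quad F_i'\,\big(\hat\mu_i-w_i^*\langle\hat v,\beta_i\rangle\big)-q'\langle\hat k,\Gamma_i\rangle\quad(j=1),$$
with derivatives evaluated at $\tau_i$.

We require these two expressions to equal $I_{i,0}$ and $I_{i,1}$. Since $F_i'\gtrsim1$, the second requirement reads $\hat\mu_i=w_i^*\langle\hat v,\beta_i\rangle+\alpha_i$, with known numbers $\alpha_i=O^*(Q)$. The sum and difference of (22) become
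$$P_{w^*}\hat v=-\sum_i\alpha_i\beta_i-\hat k,\qquad L\check v=\sum_iI_{i,0}\beta_i+\check k-2\eta u^0k .$$
By (8), the first equation has a solution $\hat v=O^*(\varepsilon)$.

By (17), the quadratic form $\int\eta u^0k^2$ on $K$ is at least $c\varepsilon\|k\|^2$. So a unique $k=O^*(1)$ makes the second equation solvable. The same form lets us add an element of $K$ of size $O^*(\varepsilon)$ to $\check v$, so that
$$k'\mapsto\varepsilon^{-2}\int\eta u^0(\check u+\check g)\,k'$$
is the prescribed last component of the data. This functional agrees with the linearized last constraint up to $O^*(\varepsilon)$. Lemma 6 now confirms (23).

*Step 3: the necks.* By (24), $|\zeta_if'|_*\lessapprox m(\varepsilon/r)^2$. By (25), its pairings with $N_0,N_1$ are $O^*(\varepsilon Q)$. Remove them by subtracting a combination of two fixed rescaled bump functions on the core. This changes $\zeta_if'$ by $O^*(\varepsilon m)$.

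The rescaled Lemma 8 then gives $\phi_i$ and $\xi_i=O^*(1)$ with
$$\mathcal L_i\phi_i+\tau_i^{d+1}|y|^{-d-3}\xi_i\cdot y=\zeta_if'+O^*(\varepsilon m),\qquad|\nabla^j\phi_i|_*\lessapprox r^{2-j}m\,(\varepsilon/r)^{1/2}\quad(j\le2).$$
Here we prescribe the constraint on $\phi_i$ to be the $i$-th datum minus the contribution of $\phi^{\rm out}$, which is $O^*(1)$.

Put $\phi=\phi^{\rm out}+\sum\zeta_i\phi_i$. By (19),
$$\mathcal L\phi+\Psi-f=\Big(\sum_i\zeta_i^2-1\Big)f'+\sum_i\big([\mathcal L_i,\zeta_i]\phi_i+(1-\zeta_i)\Psi_i\big)+O^*(\varepsilon m).$$
The explicit terms on the right are supported in $r\ge s/2$. So the right side has norm $O^*((\varepsilon/s)^{1/2})=o(1)$.

The errors in the neck constraints come from the cutoff and the change of area element, and they obey the same bound. The functions $\zeta_i\phi_i$ change the last constraint by $O^*(ns^d)=O^*(\varepsilon)$. ∎

By (21) and Proposition 9, the contraction principle gives a unique solution of (20) in the ball of radius $\varepsilon^{1/2}$. It satisfies
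$$\|\phi\|_2+\max_i|\xi_i|+\|k\|\lessapprox\varepsilon.\tag{26}$$
Set $M_p=M_\phi$ and $\Omega=\Omega_\phi$. The hypersurface $M_p$ is smooth by elliptic regularity. By (16), (17) and (26), it has the stated shape and converges to $2\Sigma$.

The hypersurface $M^0$ and the field $X$ depend smoothly on $p$. Locally in $p$, pull (20) back to a fixed manifold. Its linearization at the solution is invertible. The implicit function theorem and uniqueness show that $M_p$ is a $C^1$ family of $C^2$ hypersurfaces.

## 6. Proof of Proposition 4(a)–(c)

**Proof of (a).** Along the deformation $M_{t\phi}$ we have $|H|\lessapprox\varepsilon m$ and $|\phi|\lessapprox\varepsilon^2$. So $|M_p|-|M^0|=O^*(\varepsilon^4)$. Since $\mathcal E\asymp n\varepsilon^d\gtrsim\varepsilon^2$, it suffices to compute $|M^0|$.

Let $\Sigma_s=\{r\ge s\}$. There the area density of either sheet is $1+\frac12(|\nabla h|^2-Vh^2)+O^*(\varepsilon^2m)$. Integrate by parts, using $Lh=0$ and (16). The two sheets over $\Sigma_s$ have total area
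$$2|\Sigma_s|-\sum_iq_iZ_{\tau_i}(s)\big(1+O^*(\varepsilon/s)\big)+O^*(\varepsilon^3).$$

Now consider the area of $M^0$ over $B_s(p_i)$ minus $2|B_s(p_i)|$. It differs from the same quantity for the Euclidean catenoid by $O^*(\varepsilon^ds)$. Indeed, the core contributes $O^*(\varepsilon^{d+1})$, and elsewhere the densities differ by $O^*(\varepsilon rm)$.

The divergence theorem for the position vector gives the area of the catenoid over $|y|\le s$:
$$\frac{2\omega s^{d-1}}d\Big(s\sqrt{1-(\tau/s)^{2d-2}}+Z_\tau(s)(\tau/s)^{d-1}\Big)=\frac{2\omega s^d}d+\frac2dqZ_\tau(s)-\frac\omega d\tau^{2d-2}s^{2-d}+O(\varepsilon^{d+1}).$$
Hence the $i$-th neck contributes to $2|\Sigma|-|M^0|$ the amount
$$\Big(1-\frac2d\Big)q_iZ_{\tau_i}(s)+\frac\omega d\tau_i^{2d-2}s^{2-d}+o(\varepsilon^d)=(\gamma+o(1))\tau_i^d .$$
Summing over $i$ proves (a).

**Proof of (c).** Move $p_i$ along a geodesic with unit velocity $e$. Let $\Psi^t$ be obtained from $\Psi$ by moving the centre of $\Psi_i$ and parallel transporting its coefficient $\tau_i^{d+1}\xi_i$, with all other terms fixed. The constraints in (20) give $\int_{\Omega_t}\Psi^t=0$ for all $t$. Differentiating, and using $H=\Psi$, we obtain the exact formula
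$$\partial_e\mathcal A=-\int_\Omega\partial_t\Psi_i^t .$$

Let $Y=e\cdot\partial_y$. The Lie derivative of $g$ along $Y$ is $O(r+|z|)$. In parallel frames, $\partial_ty=-e+O(|y|^2)$. The divergence theorem therefore gives
$$\partial_e\mathcal A=\int_{M_p}\Psi_i\,Y\cdot\nu+O^*\big(|\xi_i|\varepsilon^{d+1}\big).\tag{27}$$
Rescale by $1/\tau_i$. By dominated convergence, the integral equals $-\tau_i^{d-1}(c\,\xi_i\cdot e+o(|\xi_i|))$, where $c>0$ depends only on $d$. So at a critical point all $\xi_i$ vanish, and $H=zk$.

Let $Y_k$ be a Killing field with normal component $k$ on Σ, chosen linearly in $k$. The first variation along $Y_k$ vanishes, so
$$0=\int_{M_p}zk\,Y_k\cdot\nu=\int_\Omega Y_k(zk)=\int_\Omega\big(k^2+O(|z|\,\|k\|^2)\big)\ge\big(c\varepsilon-O^*(\varepsilon^2)\big)\|k\|^2 .$$
Thus $k=0$, and $M_p$ is minimal.

**Proof of (b).** Write $\zeta=\zeta_i$. For $s/2\le r_i\le\rho$ we have $|Y\cdot\nu|\lessapprox s$. By (26), replacing $\Psi_i$ in (27) by $\zeta H=\zeta(\Psi_i+zk)$ costs $O^*(\varepsilon^ds)$. Thus
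$$\partial_e\mathcal A=\int_{M_p}\operatorname{div}_{M_p}(\zeta Y)-2\int_\Sigma\operatorname{div}_\Sigma(\zeta Y)+O^*(\varepsilon^ds),$$
where the subtracted integral is zero. The region $r_i\le8\tau_i$ contributes $O(\varepsilon^{d+1})$ to both integrals.

On a sheet $z=\pm u$, let $W(y,u,P)$, with $P=Du$, be the area density with respect to $dy$ minus that of Σ. The sheet contributes
$$\int_{r_i\ge8\tau_i}\Big(\zeta\,e\cdot W_y+W\,e\cdot D\zeta-(e\cdot Du)(W_P\cdot D\zeta)\Big)dy.\tag{28}$$
Since Σ is minimal, for bounded $P$ we have
$$W=\tfrac12(|P|^2-Vu^2)+O\big((r^2+|u|)(u^2+|P|^2)+|P|^4\big),\qquad|W_y|\lesssim u^2+(r+|u|)|P|^2 .$$
The first term in (28) is therefore pointwise $O^*(\varepsilon rm)$, and its integral is $O^*(\varepsilon^ds)$.

On the support of $D\zeta$, (16) and (26) give
$$u=Z_{\tau_i}(s)+O^*(s^2),\qquad Du=P_0+O^*(\varepsilon s),\qquad P_0:=q_iD\Phi+\nabla v(p_i)=O^*(s).$$
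Hence $W=\frac12|P_0|^2+\text{const}+O^*(\varepsilon s^2)$ and $W_P=P_0+O^*(\varepsilon s)$. Up to $O^*(\varepsilon^ds)$, (28) equals
$$\int\Big(\tfrac12|P_0|^2\,e\cdot D\zeta-(e\cdot P_0)(P_0\cdot D\zeta)\Big)dy .$$
The terms quadratic in $q_i$ or in $\nabla v(p_i)$ vanish by parity. Because $D\Phi$ and $D\zeta$ are parallel, the cross terms reduce to
$$-q_i\,(e\cdot\nabla v(p_i))\int D\Phi\cdot D\zeta=q_i\,e\cdot\nabla v(p_i).$$
There are two sheets, and $O^*(\varepsilon^ds)=o(\ell nQ^2)$ because $s/\ell\lessapprox\varepsilon^{1/d}$. This proves (b). ∎

## 7. Proofs of the main results

**Proof of Theorem A.** Suppose Σ is unstable. The maximizer $p^*$ of Proposition 5 is a critical point of $\mathcal A$. By Proposition 4, $M_n=M_{p^*}$ is minimal and satisfies assertions 1 and 2.

For assertion 3, let $V\ge0$. Testing $P_w\ge0$ on the constant function gives $\frac1n\sum nw_i\ge\Lambda-o(1)$. Maximality, (6) and Proposition 4(a) give $\mathcal E(p^*)\le(1+o(1))E_n(B)$ for every $B>\Lambda$.

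If $d=2$, the weights are asymptotically equal, so these two bounds give $nw_i\to\Lambda$ uniformly. If $d\ge3$, the second bound says that the $L^{d/(d-2)}$ mean of the $nw_i$ is at most $\Lambda+o(1)$. Strict convexity then gives $\frac1n\sum|nw_i-\Lambda|\to0$. In both cases the area asymptotics follow from Proposition 4(a).

Any limit $\varrho\,dx$ of $\sum w_i\delta_{p_i}$ satisfies $-L+\varrho\ge0$ and $\int\varrho=\int V$. The constant function therefore has zero energy and is a ground state. Hence $\varrho=V$, which gives the equidistribution.

Conversely, suppose Σ is stable. If it is strictly stable, the graphs of small multiples of the first eigenfunction foliate a neighbourhood of Σ, with mean curvature vectors pointing toward Σ. Otherwise $K$ contains a positive function, and the corresponding Killing flow foliates a neighbourhood by minimal copies of Σ. In either case, the maximum principle shows that a closed connected minimal hypersurface in this neighbourhood is a minimal leaf, of area $|\Sigma|$. By the monotonicity formula, connected minimal hypersurfaces converging to $2\Sigma$ would eventually lie in the neighbourhood. So no such sequence exists. ∎

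**Proof of Corollary B.** By [Z, MN], for a bumpy metric in these dimensions $\omega_1$ is the area of a two-sided embedded minimal hypersurface of multiplicity one and index one. Apply Theorem A to its unstable component Σ. Then $b_1(M_n)\ge n-1$. In the orientable case with $d=2$, the genus of $M_n$ is $2\operatorname{genus}(\Sigma)+n-1$. ∎

**Proof of Corollary C.** Doubling $S^d$ with $n$ necks gives $\#_{n-1}(S^1\times S^{d-1})$. On the equator, $L=\Delta+d$. Its kernel consists of the linear functions, which come from rotations, so Theorem A applies.

The identity component of the symmetry group of $M_n$ preserves each component of $\{|\mathrm{II}|\ge c/\varepsilon\}$. It therefore moves every $p_i$ by $o(1)$. The $p_i$ become dense in the equator, so this subgroup lies in an arbitrarily small neighbourhood of the identity in $SO(d+2)$. Hence it is trivial, and the compact symmetry group is finite.

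Self-shrinkers are the minimal hypersurfaces of $e^{-|x|^2/2d}\,dx^2$. On the sphere of radius $\sqrt{2d}$, the Jacobi operator is $\Delta+1$ up to positive factors. The eigenvalues of $-\Delta$ are $j(j+d-1)/2d\ne1$, so this sphere is unstable and nondegenerate.

On a minimal Clifford product, $L=\Delta+2d$. Its kernel is spanned by products of linear functions on the two factors, which come from rotations. Finally, for $g\ge2$ the Lawson surface $\xi_{g,1}$ has index $2g+3$, and all its Jacobi fields come from rotations [KW]. Theorem A applies in each case. ∎
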